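\documentclass[a4paper]{amsart}
\usepackage{amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Num}{\operatorname{Num}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\stmod}{\operatorname{stmod}}
\newcommand{\pf}{\mathrm{perf}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\hH}{\widehat H}
\newcommand{\bbA}{\mathbb A}
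\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\Ga}{\mathbb G_{a(r)}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\mcC}{\mathcal C}
\newcommand{\mcG}{\mathcal G}
\newcommand{\mcJ}{\mathcal J}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcY}{\mathcal Y}
\newcommand{\lra}{\longrightarrow}

\title[Endotrivial modules for finite group schemes]{The Picard group of the stable module category of a finite group scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The group of endotrivial modules of an arbitrary finite group scheme is proved to be finitely generated, answering a question of Carlson and Nakano. Over an algebraically closed field of characteristic $p$ the group is determined up to $p$-torsion: a subgroup of index at most two becomes, on inverting $p$, the Picard group of an explicit stack of $\pi$-points. In particular its rank is the Picard number of the projective spectrum of the cohomology ring.
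\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the invertible objects in the singularity category of a finite group scheme $G$ over a field $k$ of characteristic $p>0$. The group algebra $kG$ is self-injective, so this category is the stable module category $\stmod G$. A finite dimensional module $M$ is \emph{endotrivial} if $M\otimes M^*$ is the direct sum of $k$ and a projective module, that is, if $M$ is invertible in $\stmod G$. The stable classes of such modules form an abelian group $T(G)$.

Write $H^\bullet(G,k)$ for the cohomology ring when $p=2$ and for its even part otherwise. It is finitely generated \cite{FS}, so
\[
X:=\Proj H^\bullet(G,k)
\]
is a projective scheme. In many ways $\stmod G$ resembles a derived category of sheaves on $X$. Its thick tensor ideals correspond to the specialisation closed subsets of $X$ \cite{FP07,BIKP18}. Benson, Iyengar, Krause, and Pevtsova \cite{BIKP19,BIKP21} proved that Serre duality localises to every point of $X$, the local Serre functor being given by an endotrivial module. It is natural to ask whether the resemblance extends to the whole Picard group $T(G)$.

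For finite groups a great deal is known, starting from the work of Dade \cite{Dade}. Puig \cite{Puig} proved finite generation for $p$-groups and Alperin \cite{Alperin} found the rank; both results were extended to all finite groups in \cite{CMN}. Carlson and Th\'evenaz \cite{CT} completed the classification for $p$-groups, Balmer \cite{Ba10} identified $T(G)\otimes\bbQ$ with $\Pic(X)\otimes\bbQ$, and Grodal \cite{Grodal} described the modules that are trivial on a Sylow subgroup. These results rest on restriction to finitely many elementary abelian subgroups. For a group scheme the corresponding subgroups move in families.

Carlson and Nakano \cite{CN1,CN2} computed $T(G)$ for various Frobenius kernels and proved that, for any $G$, there are only finitely many endotrivial modules of each dimension. They asked whether $T(G)$ is always finitely generated. To our knowledge this has remained open. Our first result settles it.

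\begin{theorem}
\label{thm:main1}
For every finite group scheme $G$ over a field of positive characteristic, the group $T(G)$ is finitely generated.
\end{theorem}

Now let $k$ be algebraically closed. Let $T^+(G)$ be the subgroup of $T(G)$ given by the modules of dimension $1$ modulo $p$; it has index at most two. In Section~\ref{sec:families} we construct a stack $\mcY_G$. Its points are pairs, up to scaling and conjugation, consisting of an infinitesimal one-parameter subgroup of $G$ and a vector in an elementary abelian subgroup that centralises it. We take its perfection, so that $p$ is invertible in $\Pic(\mcY_G)$. Each $M$ in $T^+(G)$ determines a line bundle $L(M)$ on $\mcY_G$.

\begin{theorem}
\label{thm:main2}
The assignment $M\mapsto L(M)$ induces an isomorphism
\[
T^+(G)\otimes\bbZ[1/p]\xrightarrow{\ \sim\ }\Pic(\mcY_G)\,.
\]
If the group of components of $G$ is a $p$-group, for example if $G$ is infinitesimal or unipotent, then the right hand side is $\Pic(X)\otimes\bbZ[1/p]$.
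\end{theorem}

The kernel of $L$ is thus the $p$-torsion subgroup of $T^+(G)$. It is finite by Theorem~\ref{thm:main1}, and we do not determine it.

\begin{corollary}
\label{cor:rank}
The rank of $T(G)$ is the Picard number of $X$. Every numerically trivial line bundle on $X$ has finite order, and $\Pic^0(X)_{\mathrm{red}}$ is unipotent.
\end{corollary}

Section~\ref{sec:examples} makes this explicit for restricted Lie algebras, giving an analogue of Alperin's formula.

The main new ingredient is Proposition~\ref{pr:bound}. It bounds the dimension of any module without projective summands by the cohomology of a complex of sheaves on a projective variety. Kleiman's boundedness theorem then shows that only finitely many endotrivial modules have a numerically trivial line bundle, and Theorem~\ref{thm:main1} follows from the theorem of the base. The second ingredient, Proposition~\ref{pr:local}, is a local triviality statement proved by descent along the diagonal of $G\times G$.

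The construction of vector bundles from a universal nilpotent operator is due to Friedlander and Pevtsova \cite{FP11}; see also \cite{BP}. In the opposite direction we use Balmer's construction of invertible objects from line bundles \cite{Ba10}, and the passage from $p$-groups to arbitrary component groups uses his descent theory \cite{Ba12,Ba15}.

\section{Families of \texorpdfstring{$\pi$}{pi}-points}
\label{sec:families}
From now on $k$ is algebraically closed, unless stated otherwise, and modules are finite dimensional. We assume $kG$ is not semisimple, for otherwise there is nothing to prove. One has $G=G^0\rtimes\pi$, with $G^0$ infinitesimal and $\pi=G(k)$. Tate cohomology is denoted $\hH^*$.

\subsection*{Supports and Jordan types}
A \emph{$\pi$-point} is a flat map $k[t]/(t^p)\to kG$ that factors through the group algebra of an abelian unipotent subgroup scheme. We identify it with the image $\alpha$ of $t$. Restriction along $\alpha$ in cohomology determines a closed point of $X$, and this point is in the support of $M$ exactly when $\alpha$ does not act freely on $M$ \cite{FP07}.

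An operator $\alpha$ on a vector space, with $\alpha^p=0$, is of \emph{unit type} if it has one Jordan block of size $1$ and all other blocks of size $p$. Then $\Ker\alpha/\Img\alpha^{p-1}$ is one dimensional. We need the following known facts.

\begin{enumerate}[\quad\rm(A)]
\item Every closed subset of $X$ is a support, the support of a tensor product is the intersection of the supports, and only projective modules have empty support. The thick tensor ideal generated by $M$ consists of the modules whose support lies in that of $M$. See \cite{FP07} and \cite[Theorem~10.3]{BIKP18}. The scheme $X$, being the support of the indecomposable object $k$, is connected \cite{Ba07}.
\item On an endotrivial module every $\pi$-point has a single non-free block, of size $1$ or $p-1$ \cite[Theorem~5.6]{CFP}. Hence $T^+(G)$ has index at most two, and every $\pi$-point is of unit type on its members.
\item Let $\Lambda=k[z_1,\dots,z_n]/(z_i^p)$ and let $\alpha\in\rad\Lambda\setminus\rad^2\Lambda$ be of unit type on a $\Lambda$-module. Then so is every element of $\alpha+\rad^2\Lambda$. This is a case of \cite[Theorem~4.10]{FPS}, since unit type is maximal among Jordan types of a given dimension.
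\end{enumerate}

\subsection*{The universal operator}
Fix $r\ge1$, no less than the height of $G^0$, and set $d=p^{r-1}$. Write $k\Ga=k[u_0,\dots,u_{r-1}]/(u_i^p)$ with the standard generators.

\begin{construction}
\label{con:Y}
Let $E\le\pi$ be an elementary abelian $p$-subgroup, possibly trivial. Let $Z_E$ be its centraliser in $G^0$, let $J_E$ be the radical of $kE$, and identify $E\otimes k$ with $J_E/J_E^2$. Consider the reduced affine scheme
\[
W_E:=\Hom(\Ga,Z_E)_{\mathrm{red}}\times(E\otimes k)\,.
\]
Let $c\in\Gm$ send $(\varphi,a)$ to $(\varphi(c\,\cdot),c^da)$. The coordinates of $\varphi(u_i)\in kG$ have weight $p^i$, and together with those of $a$ they generate $k[W_E]$. Adjoin $p^i$-th roots of the coordinates of weight $p^i$, and factor out the nilpotents. The result is a graded algebra $B_E$ generated in degree one, and $\Spec B_E\to W_E$ is bijective. Set
\[
Y_E:=\Proj B_E\qquad\text{and}\qquad Y:=\bigsqcup_E Y_E\,.
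\]

For a nonzero $k$-point $w=(\varphi,a)$ of $W_E$, consider the affine space
\[
\bbA_w:=\varphi(u_{r-1})+\{b\in J_E\mid b\text{ lifts }a\}\subseteq kG\,.
\]
The subgroup scheme $U_w:=\varphi(\Ga)\times E$ has a group algebra of the form $\Lambda$ in (C), and $\bbA_w$ lies in $\rad\Lambda\setminus\rad^2\Lambda$. So its elements are $\pi$-points, and they all define the same point of $X$. Choose a basis $g_1,\dots,g_s$ of $E$ and set
\[
\theta:=\varphi(u_{r-1})+\sum_j a_j(g_j-1)\ \in\ kG\otimes B_E\,.
\]
This element has degree $d$ and satisfies $\theta^p=0$. Its value $\theta_w$ at $w$ lies in $\bbA_w$.
\end{construction}

Restriction along $\theta$ gives homomorphisms $H^\bullet(G,k)\to k[W_E]$ that send degree $n$ to weight $npd/2$. Each $\theta_w$ is a $\pi$-point, so these define a morphism
\[
f\colon Y\lra X\,.
\]
It is finite, since it pulls an ample line bundle back to an ample one.

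For $a\in E\otimes k$ there is a least subgroup $E(a)\le E$ with $a\in E(a)\otimes k$. We identify a point $(\varphi,a)$ of $W_E$ with the point $(\varphi,a)$ of $W_{E(a)}$, and write $W$ for the resulting set of pairs. The group $\pi$ acts on $W$ by conjugation. A point $y\in Y(k)$ determines a $\Gm$-orbit $[y]$ in $W\setminus\{0\}$.

\begin{lemma}
\label{le:quillen}
The map $f$ is surjective, and the following statements hold.
\begin{enumerate}[\quad\rm(1)]
\item $f(y)=f(y')$ if and only if $g[y]=[y']$ for some $g\in\pi$.
\item Two points of $W$ with the same image in $\Spec H^\bullet(G,k)$ are $\pi$-conjugate.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $W_E\to\Spec H^\bullet(Z_E\times E,k)$ is bijective on $k$-points. Indeed, by the K\"unneth formula it is the product of the corresponding maps for $Z_E$ and $E$. The first is bijective by \cite[Theorem~5.2]{SFB}, and the second by inspection.

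Consider the points of $\Proj H^\bullet(Z_E\times E,k)$ that do not come from $Z_E\times E'$ for any $E'<E$. They are those with $E(a)=E$. By the Quillen decomposition \cite[Theorem~4.12]{FP07}, $X$ is the disjoint union, over the conjugacy classes of $E$, of the quotients of these sets by $N_\pi(E)$. This gives surjectivity and (1).

For (2), apply (1) to $G\times\alpha_p$, whose set of pairs is $W\times k$. It gives $(w',1)=c\,g\,(w,1)$ for some $c\in k^\times$ and $g\in\pi$, and the last coordinate forces $c=1$.
\end{proof}

\subsection*{Perfect schemes}
The perfection of a $k$-scheme $Z$ of finite type is denoted $Z^\pf$. One has $\Pic(Z^\pf)=\Pic(Z)\otimes\bbZ[1/p]$. On perfect schemes, line bundles and their morphisms satisfy descent along proper surjections; see Bhatt and Scholze \cite[Theorem~4.1]{BS}.

In particular, suppose we are given two line bundles on $Z^\pf$ and an isomorphism between their fibres at each $k$-point. If these come from an isomorphism of line bundles over some finite cover of $Z$, then they come from one over $Z^\pf$. We then call them \emph{algebraic}.

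A line bundle on an affine space is trivial, and its trivialisation is unique up to a scalar. Its fibres are therefore canonically identified with one another.

\begin{lemma}
\label{le:homotopy}
For a line bundle on $Z\times\bbA^1$, the canonical identifications of its fibres at $(z,0)$ and $(z,1)$ are algebraic.
\end{lemma}

\begin{proof}
We may replace $Z$ by its normalisation, and then the bundle is pulled back from $Z$.
\end{proof}

\subsection*{The stack}
Consider the set
\[
R:=\{(y,g,y')\mid y,y'\in Y(k),\ g\in\pi,\ g[y]=[y']\}\,.
\]
Fix $E$, $E'$ and $g$. The triples with $y\in Y_E$ and $y'\in Y_{E'}$ are parametrised by the closed subvariety of $Y_E$ on which
\begin{equation}
\label{eq:R}
\varphi\text{ centralises }g^{-1}E'g\qquad\text{and}\qquad a\in(E\cap g^{-1}E'g)\otimes k\,.
\end{equation}
After perfection, $R$ is thus a groupoid in schemes acting on $Y^\pf$. We define $\mcY_G$ to be the quotient stack. Concretely, a line bundle on $\mcY_G$ is a line bundle $\mcL$ on $Y^\pf$ with algebraic isomorphisms $\mcL_y\to\mcL_{y'}$, for $(y,g,y')\in R$, that are compatible with composition.

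\begin{lemma}
\label{le:coarse}
The map $f^*\colon\Pic(X^\pf)\to\Pic(\mcY_G)$ is injective and its cokernel is killed by $|\pi|$. It is bijective if $\pi$ is a $p$-group. Every line bundle on $\mcY_G$ has endomorphism ring $k$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:quillen}, $R$ is a finite cover of $Y\times_XY$. Descent for morphisms gives injectivity.

The stabiliser of $[y]$ in $\pi$ acts on $\mcL_y$ by a character. If all these characters are trivial, the isomorphism $\mcL_y\to\mcL_{y'}$ does not depend on $g$. We then have a descent datum for $f$, so $\mcL$ descends to $X^\pf$. This applies to $\mcL^{|\pi|}$ always, and to $\mcL$ itself when $\pi$ is a $p$-group.

An endomorphism of $\mcL$ is a locally constant function on $Y$ that is constant on the fibres of $f$. It is constant because $X$ is connected.
\end{proof}

\section{The line bundle of an endotrivial module}
\label{sec:bundle}
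Let $M$ be in $T^+(G)$. The operator $\theta\colon M\otimes\mcO_Y\to M\otimes\mcO_Y(d)$ is of unit type at every point, by (B). Since $Y$ is reduced, $\theta$ is Zariski locally conjugate to a constant matrix. So
\[
L(M):=\Ker\theta/\Img\theta^{p-1}
\]
is a line bundle on $Y$, a subquotient of $M\otimes\mcO_Y$. It is functorial for stable morphisms, because the same formula gives zero on projective modules.

\begin{proposition}
\label{pr:L}
The bundle $L(M)$ is naturally a line bundle on $\mcY_G$, and $L\colon T^+(G)\to\Pic(\mcY_G)$ is a homomorphism of groups.
\end{proposition}

\begin{proof}
Let $w=(\varphi,a)$ be a nonzero point of $W_E$. The lines $\Ker\alpha/\Img\alpha^{p-1}$, for $\alpha\in\bbA_w$, form a line bundle on an affine space. They are thus canonically identified with a single line $L_w(M)$.

This line does not change when $w$ is scaled. Nor does it change when $E$ is replaced by $E(a)$, for that replaces $\bbA_w$ by an affine subspace. Multiplication by $g\in\pi$ on $M$ gives isomorphisms $L_w(M)\to L_{gw}(M)$, compatible with composition.

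We check that these are algebraic on the subvariety \eqref{eq:R}. Use a basis of $E\cap g^{-1}E'g$ to define an operator $\theta''$ as in Construction~\ref{con:Y}, and let $\theta'$ be the operator for $E'$. The straight lines from $\theta$ to $\theta''$, and from $\theta''$ to $g^{-1}\theta'g$, consist of $\pi$-points. So Lemma~\ref{le:homotopy} applies to each of them.

Now let $N$ also be in $T^+(G)$. For $\alpha\in\bbA_w$ the comultiplication of $kU_w$ has the form
\[
\alpha\mapsto\alpha\otimes1+1\otimes\alpha+\omega\qquad\text{with}\quad\omega\in\rad kU_w\otimes\rad kU_w\,.
\]
For $t\in k$ consider the operator
\[
\alpha_t:=\alpha\otimes1+1\otimes\alpha+t\omega
\]
on $M\otimes N$. The operator $\alpha_0$ is of unit type, and its line is $L_w(M)\otimes L_w(N)$. By (C), applied to $kU_w\otimes kU_w$, every $\alpha_t$ is of unit type. The line of $\alpha_1$ is $L_w(M\otimes N)$.

The pairs $(\alpha,t)$ again form an affine space. We therefore get an isomorphism
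\[
L_w(M)\otimes L_w(N)\xrightarrow{\ \sim\ }L_w(M\otimes N)
\]
that is independent of $\alpha$ and commutes with scaling and with $\pi$. It is algebraic by Lemma~\ref{le:homotopy}, applied to the family $\theta_t$ on $Y\times\bbA^1$.
\end{proof}

\section{Boundedness}
\label{sec:bounded}
For an arbitrary module $M$, let $\mcC(M)$ be the doubly infinite complex of vector bundles on $Y$
\[
\cdots\xrightarrow{\ \theta^{p-1}\ }M\otimes\mcO_Y\xrightarrow{\ \theta\ }M\otimes\mcO_Y(d)\xrightarrow{\ \theta^{p-1}\ }M\otimes\mcO_Y(pd)\xrightarrow{\ \theta\ }\cdots
\]
with $M\otimes\mcO_Y$ in degree zero. Given a coherent sheaf $\mcG$ on $Y$, set
\[
h^i_\mcG(M):=H^i(Y,\mcC(M)\otimes\mcG)\,.
\]
This hypercohomology is computed by the \v Cech complex $\check C$ of a finite affine cover. It is finite dimensional, since $Y$ is projective.

\begin{lemma}
\label{le:test}
For each $\mcG$ there is an object $P_\mcG$ of $\stmod G$ with natural isomorphisms $\hH^i(G,P_\mcG\otimes M)\cong h^i_\mcG(M)$. For a suitable $\mcG$, the object $P_\mcG$ generates $\stmod G$ as a thick tensor ideal.
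\end{lemma}

\begin{proof}
The coordinate algebra $k[G]$ has two commuting regular actions. Form $\mcJ:=\mcC(k[G])$ using one of them, and view it as a complex of $G$-modules through the other. Then
\[
(\mcJ\otimes M)^G\cong\mcC(M)\,.
\]
Each $\theta_w$ acts freely on $k[G]$, so $\mcJ$ is locally split exact as a complex of sheaves. Thus $\check C(\mcJ\otimes\mcG)$ is an acyclic complex of injective $G$-modules, not necessarily finite dimensional.

Let $\mathcal Z$ be the bundle of cycles of $\mcJ$ in degree zero. The complex $\mathbf R\Gamma(Y,\mathcal Z\otimes\mcG)$ of $G$-modules has finite dimensional total cohomology. Let $P_\mcG$ be its image in the singularity category $\stmod G$. It has the injective resolution $\check C(\mcJ^{\ge0}\otimes\mcG)$, which agrees with $\check C(\mcJ\otimes\mcG)$ in high degrees. So the latter complex is a Tate resolution of $P_\mcG$, and this gives the stated isomorphisms.

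By \cite[Theorem~7.38]{Rouquier} we may choose $\mcG$ to generate the bounded derived category of coherent sheaves on $Y$, as a thick subcategory. By (A) it suffices to prove that $P_\mcG$ has support $X$.

Suppose a closed point $x$ is not in the support, and choose $M$ with support $\{x\}$. Then $P_\mcG\otimes M$ is projective, so $h^*_\mcG(M)=0$. Hence $h^*_{\mcG'}(M)=0$ for every coherent sheaf $\mcG'$. Take for $\mcG'$ the residue field at a point $y$ above $x$. We find that $\theta$ acts freely on $M$ at $y$, contradicting the choice of $M$.
\end{proof}

\begin{proposition}
\label{pr:bound}
There exist a constant $c$, integers $i_1,\dots,i_n$ and coherent sheaves $\mcG_1,\dots,\mcG_n$ on $Y$, depending only on $G$, such that
\[
\dim_kM\le c\sum_{j=1}^n\dim_kh^{i_j}_{\mcG_j}(M)
\]
for every $G$-module $M$ without nonzero projective summands.
\end{proposition}

\begin{proof}
Such a module embeds in the injective hull of its socle, and
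\[
\Hom_G(S,M)=\hH^0(G,S^*\otimes M)
\]
for each simple module $S$. So it suffices to bound the dimensions of these spaces.

Take $\mcG$ as in Lemma~\ref{le:test}. The object $S^*$ is a direct summand of an iterated extension of finitely many shifts of objects $P_\mcG\otimes S'$, with $S'$ simple. Hence $\dim_k\hH^0(G,S^*\otimes M)$ is at most the sum of the dimensions of a fixed finite list of spaces $h^i_\mcG(S'\otimes M)$.

It remains to remove $S'$. We work on one $Y_E$, and write $B=B_E$. Consider
\[
\mathbb U:=B\otimes k(\Ga\times E)\,.
\]
This is a graded Hopf algebra over $B$, with $u_i$ of degree $p^i$ and $kE$ in degree zero. Its augmentation ideal $I$ is nilpotent. Since $\varphi$ centralises $E$, the universal $\varphi$ and the inclusion of $E$ define a homomorphism of group schemes over $B$. Thus $M\mapsto M\otimes B$ is a tensor functor to graded $\mathbb U$-modules. The operator $\theta$ comes from an element of $\mathbb U$, so the construction $\mcC$ extends to an exact functor on finitely generated graded $\mathbb U$-modules.

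Represent $\mcG$ by a finitely generated graded $B$-module, with trivial $\mathbb U$-action, and let $Q$ be its tensor product with $S'$. The submodules $I^jQ$ form a finite filtration whose subquotients $Q_j$ have trivial action. Tensor this filtration with $M\otimes B$ and apply $\mcC$. One gets a finite filtration of $\mcC(S'\otimes M)\otimes\mcG$ with subquotients $\mcC(M)\otimes\widetilde Q_j$, where the sheaves $\widetilde Q_j$ do not depend on $M$. The long exact sequences in hypercohomology complete the proof.
\end{proof}

Let $\Num(Y)$ be the group of line bundles on $Y$ modulo numerical equivalence. It is free abelian of finite rank, and the numerically trivial line bundles form a bounded family \cite[Theorems~4.6, 4.7, 5.1]{Kleiman}. Since $\Num(Y)$ has no torsion, Proposition~\ref{pr:L} shows that the numerical class of $L(M)$ defines a homomorphism
\[
\lambda\colon T^+(G)\lra\Num(Y)\,.
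\]

\begin{theorem}
\label{thm:kernel}
The kernel of $\lambda$ is finite.
\end{theorem}

\begin{proof}
Let $M$ be a module in $T^+(G)$ without projective summands. Locally on $Y$, the operator $\theta$ is a constant matrix of unit type. The cohomology sheaves of $\mcC(M)\otimes\mcG$ are therefore
\[
L(M)\otimes\mcG(npd)\ \text{ in degree }2n,\qquad L(M)\otimes\mcG(npd+d)\ \text{ in degree }2n+1\,.
\]
By Proposition~\ref{pr:bound} and the hypercohomology spectral sequence, $\dim_kM$ is bounded by a fixed finite sum of terms $\dim_kH^a(Y,L(M)\otimes\mcG')$.

When $\lambda(M)=0$ the bundle $L(M)$ lies in a bounded family. By semicontinuity these terms, and so also $\dim_kM$, are bounded independently of $M$. There are only finitely many endotrivial modules of each dimension, by the main theorem of \cite{CN2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
For $k$ algebraically closed the result follows from Theorem~\ref{thm:kernel}, since $\Num(Y)$ is finitely generated.

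In general, let $K$ be an algebraic closure of $k$. It suffices to see that the map $T(G)\to T(G_K)$ is injective. Suppose $M_K$ is stably isomorphic to $K$. The space of stable maps $k\to M$ is then one dimensional, and a generator becomes an isomorphism over $K$. Its cone is therefore projective.
\end{proof}

\section{Local triviality}
\label{sec:local}
For a closed point $x$ of $X$, the localisation of $\stmod G$ at $x$ has the same objects, and graded morphisms $H^*(G,M^*\otimes N)_x$. Here the subscript denotes homogeneous localisation, after which Tate cohomology and ordinary cohomology agree. A module is \emph{locally trivial} if it is isomorphic to $k$ at every $x$. The set of $x$ at which it is so is open.

The locally trivial modules form a subgroup $T_\loc(G)$ of $T^+(G)$. The transition functions between local trivialisations define a homomorphism $\tau\colon T_\loc(G)\to\Pic(X)$. The Balmer spectrum of $\stmod G$ is $X$ as a ringed space \cite[Theorem~7.5]{FP07}, so Balmer's theorem \cite[Theorem~3.9]{Ba10} says that $\tau$ induces an isomorphism
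\begin{equation}
\label{eq:balmer}
T_\loc(G)\otimes\bbZ[1/p]\xrightarrow{\ \sim\ }\Pic(X^\pf)\,.
\end{equation}

\begin{lemma}
\label{le:compatible}
For $M$ in $T_\loc(G)$ one has $L(M)\cong f^*\tau(M)$ on $\mcY_G$.
\end{lemma}

\begin{proof}
A local trivialisation is a fraction $b/\zeta$, with $b\colon\Omega^nk\to M$ and $\zeta\colon\Omega^nk\to k$ in $H^\bullet(G,k)$. The module $\Omega^nk$ is in $T^+(G)$, and $L(b)L(\zeta)^{-1}$ trivialises $L(M)$ over the preimage of the open set in question. For $\zeta'$ of the same degree as $\zeta$, one has $L(\zeta')L(\zeta)^{-1}=f^*(\zeta'/\zeta)$ by the definition of $f$. So the two bundles have the same transition functions.
\end{proof}

\begin{proposition}
\label{pr:power}
Every $M$ in $T^+(G)$ has a locally trivial tensor power.
\end{proposition}

\begin{proof}
By Lemmas~\ref{le:coarse} and~\ref{le:compatible} and \eqref{eq:balmer}, there are $n\ge1$ and $M'\in T_\loc(G)$ with $L(M^{\otimes n})\cong L(M')$. Then $M^{\otimes n}\otimes M'^*$ is in the kernel of $\lambda$, so it has finite order by Theorem~\ref{thm:kernel}.
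\end{proof}

\begin{proposition}
\label{pr:local}
If $\pi$ is a $p$-group, then for every $M$ in $T^+(G)$ there is a power $q$ of $p$ such that $M^{\otimes q}$ is locally trivial.
\end{proposition}

\begin{proof}
Replacing $M$ by a $p$-power, we may assume by Proposition~\ref{pr:power} that $M^{\otimes m}$ is locally trivial for some $m$ prime to $p$. Fix a closed point $x$ of $X$. Since $X$ is noetherian, it suffices to find a $p$-power of $M$ that is trivial at $x$.

Let $\delta\colon G\to G\times G$ be the diagonal, and let $\Delta:=k[G]$ with $G\times G$ acting by left and right translation. This is the algebra coinduced from the trivial module along $\delta$. Consider the normalised Amitsur complex
\[
\Delta\lra\Delta\otimes(\Delta/k)\lra\Delta\otimes(\Delta/k)^{\otimes2}\lra\cdots
\]
It is a differential graded algebra. Let $A_n$ be its quotient by the terms of degree greater than $n$. If $\xi\colon I\to k$ is the fibre of $k\to\Delta$, then the fibre of $k\to A_n$ is $\xi^{\otimes(n+1)}$.

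Below, cohomology of $G$ is localised at $x$, and cohomology of $G\times G$ is localised at the preimage of $x$ in $H^\bullet(G\times G,k)$. For $V$ in $T^+(G)$, let $N_V$ be the $G\times G$-module $V\boxtimes V^*$. Say that $V$ is \emph{$n$-trivial} if the image of
\[
\hH^*(G\times G,N_V\otimes A_n)\lra\hH^*(G\times G,N_V\otimes\Delta)=\hH^*(G,V\otimes V^*)\lra\hH^*(G,k)
\]
contains a homogeneous unit. This depends only on the stable class of $V$, as $A_n$ is built from $\Delta$-modules. Since $A_n$ is an algebra, tensor products of $n$-trivial modules are $n$-trivial. Locally trivial modules are $n$-trivial for every $n$.

\begin{claim}
The module $M$ is $n$-trivial for every $n$.
\end{claim}

Set $N=N_M$. The representation $G\to M\otimes M^*$ is an invariant element $s$ of $N\otimes\Delta$. In the stable category $N^{\otimes j}\otimes\Delta$ is a free $\Delta$-module of rank one, with generator $s^j$.

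Tensor the Amitsur complex with the tensor algebra of $N$, and filter by the Amitsur degree. This gives a multiplicative spectral sequence in Tate cohomology. Its first page is the normalised complex of a cosimplicial graded commutative ring, so the later pages are graded commutative.

Let $\chi\in k[G]$ be the character of $M$. The two images of $s$ in $\hH^0(G\times G,N\otimes\Delta\otimes\Delta)$ differ by multiplication by the function
\[
u(g,h)=\chi(gh^{-1})/\dim M\,.
\]
Since $G(k)$ is a $p$-group, $u$ takes the value $1$ at every $k$-point. So $u^{q_0}=1$ for some power $q_0$ of $p$, and $s^{q_0}$ survives to the second page. By the Leibniz rule, the $p$-th power of a class on one page survives to the next; compare \cite{MNN}. Hence $s^q$ lifts to $\hH^0(G\times G,N^{\otimes q}\otimes A_n)$ for some power $q$ of $p$. Its image in $\hH^0(G,k)$ is $(\dim M)^q=1$, so $M^{\otimes q}$ is $n$-trivial.

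Choose $a,b\ge0$ with $aq-bm=1$. Then $M$ is stably isomorphic to the tensor product of $M^{\otimes aq}$ and the locally trivial module $(M^*)^{\otimes bm}$. This proves the claim.

\begin{claim}
At $x$, the module $M$ is isomorphic to a shift of $k$.
\end{claim}

Let $\sigma_1,\dots,\sigma_l$ be homogeneous generators of the kernel of $H^\bullet(G\times G,k)\to H^\bullet(G,k)$. For $\nu=(\nu_1,\dots,\nu_l)$, let $K_\nu$ be the tensor product of the fibres of the maps $\sigma_i^{\nu_i}$, each shifted so as to receive the canonical map from $k$. Write $K_1$ when all $\nu_i$ equal $1$. There are maps $k\to K_\nu\to K_1$.

We may choose $\nu$ such that
\begin{equation}
\label{eq:AR}
\begin{gathered}
\text{the image of }\hH^*(G\times G,N\otimes K_\nu)\text{ in }\hH^*(G\times G,N\otimes K_1)\\
\text{lies in the image of }\hH^*(G\times G,N)\,.
\end{gathered}
\end{equation}
Indeed, when $l=1$ the obstruction lies in the $\sigma_1$-power torsion of a noetherian module, and the transition map multiplies it by $\sigma_1^{\nu_1-1}$. In general one chooses $\nu_1,\dots,\nu_l$ in turn.

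The support of $K_\nu$ is the image of the diagonal, which is contained in the support of $\Delta$. By (A), $K_\nu$ is in the thick tensor ideal generated by $\Delta$. As $\xi\otimes\Delta=0$, it follows that $\xi^{\otimes(n+1)}\otimes K_\nu=0$ for some $n$. So $k\to K_\nu$ factors through a map $A_n\to K_\nu$.

Let $y$ in $\hH^*(G\times G,N\otimes A_{n+1})$ be a class witnessing that $M$ is $(n+1)$-trivial. By \eqref{eq:AR}, its image under
\[
A_{n+1}\lra A_n\lra K_\nu\lra K_1
\]
comes from a class $z$ in $\hH^*(G\times G,N)$.

Now restrict along $\delta$. Since $\delta^*\sigma_i=0$, the map $k\to\delta^*K_1$ has a retraction, and this induces a retraction of $k\to\delta^*A_n$. A second retraction is induced by $A_n\to\Delta$ and the counit. Since $\delta^*\xi=0$, the map $\delta^*A_{n+1}\to\delta^*A_n$ factors through $k\to\delta^*A_n$, so the two retractions agree on $\delta^*A_{n+1}$. Therefore $\delta^*z$ and $y$ have the same image in $\hH^*(G,k)$, and this image is a unit.

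By the K\"unneth formula, $z$ lies in a localisation of $H^*(G,M)\otimes H^*(G,M^*)$. Hence there are maps $k\to\Omega^{-i}M$ and $\Omega^{-i}M\to\Omega^{-j}k$ whose composite is invertible at $x$. An invertible object has a local endomorphism ring at $x$, so it is indecomposable there. This proves the claim.

\medskip

Set $e=2$ if $p$ is odd and $e=1$ if $p=2$. Restricting to a $\pi$-point above $x$ shows that the shift just found is divisible by $e$. It remains to show that the greatest common divisor of the degrees of the classes in $H^\bullet(G,k)$ not vanishing at $x$ is $e$ times a power of $p$.

Suppose instead that it is divisible by $e\ell$, for a prime $\ell\ne p$. Let $w\in W$ lie above $x$, and let $c$ be a primitive $\ell$-th root of unity. Then $w$ and $cw$ have the same image in $\Spec H^\bullet(G,k)$. By Lemma~\ref{le:quillen}, $cw=gw$ for some $g\in\pi$. As $\pi$ is a $p$-group, $c^{|\pi|}$ is a nontrivial scalar fixing $w$. This is impossible, since all the weights on $W$ are powers of $p$.
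\end{proof}

\section{The classification}
\label{sec:classification}
For a subgroup $H\le\pi$ set $G_H:=G^0\rtimes H$. The stack $\mcY_{G_H}$ is obtained by using only the subgroups $E\le H$ and the elements $g\in H$. The functor $L$ commutes with restriction to $G_H$ and with conjugation.

Let $P$ be a Sylow $p$-subgroup of $\pi$, and put $P_g:=P\cap gPg^{-1}$. The algebra $k[\pi/P]$ is separable and has $k$ as a direct summand. Its modules in $\stmod G$ form the category $\stmod G_P$. Balmer's descent theorem \cite{Ba12} then gives the following description.

\begin{quote}
Restriction identifies $\stmod G$ with the category of objects $M$ of $\stmod G_P$ equipped with isomorphisms $c_g\colon{}^gM\to M$ over $G_{P_g}$, for $g\in\pi$, that extend the action of $P$ and satisfy the cocycle condition on triple intersections.
\end{quote}

This is spelled out for finite groups in \cite{Ba15}. The only further input there is the decomposition of the powers of $\pi/P$ into orbits, which is unaffected by $G^0$.

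\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Suppose first that $\pi$ is a $p$-group. By Proposition~\ref{pr:local}, the groups $T^+(G)$ and $T_\loc(G)$ agree once $p$ is inverted. The result then follows from \eqref{eq:balmer} and Lemmas~\ref{le:coarse} and~\ref{le:compatible}.

For the general case we use the following observation.
\begin{equation}
\label{eq:ff}
\begin{gathered}
\text{If $M\cong M'$ in $T^+(G_H)$, then $L$ maps the stable isomorphisms}\\
\text{$M\to M'$ bijectively onto the isomorphisms $L(M)\to L(M')$.}
\end{gathered}
\end{equation}
Indeed, if $kG_H$ is not semisimple then both sets are torsors under $k^\times$, by Lemma~\ref{le:coarse}. Otherwise both sets have one element.

\emph{Injectivity.} Let $t$ be a trivialisation of $L(M)$ on $\mcY_G$. By the first case, after replacing $M$ by a $p$-power we may assume that $M$ is trivial over $G_P$. By \eqref{eq:ff} there is an isomorphism $s\colon k\to M$ over $G_P$ such that $L(s)$ is the restriction of $t$. Over $G_{P_g}$, the maps $s$ and ${}^gs$ both induce $t$, so they are equal. Thus $s$ descends to an isomorphism over $G$.

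\emph{Surjectivity.} Let $\mcL$ be a line bundle on $\mcY_G$. We are free to replace it by a $p$-power. By the first case, we may assume there are $M\in T^+(G_P)$ and an isomorphism $t\colon L(M)\to\mcL$ over $\mcY_{G_P}$.

Over $G_{P_g}$ the modules $M$ and ${}^gM$ have isomorphic line bundles. By the first case again, they differ by $p$-torsion. After passing to a further $p$-power we may assume they are isomorphic, for every $g\in\pi$.

By \eqref{eq:ff} there is a unique isomorphism $c_g\colon{}^gM\to M$ over $G_{P_g}$ that corresponds, under $t$, to the action of $g$ on $\mcL$. Uniqueness implies that the $c_g$ extend the action of $P$ and satisfy the cocycle condition. So $M$ is the restriction of a $G$-module $M'$. It lies in $T^+(G)$, because restriction to $G_P$ detects stable isomorphisms.

Finally, we extend $t$ to $\mcY_G$. Every $E$ is conjugate into $P$, so we can transport $t$ to each $Y_E$. The result is an isomorphism on $\mcY_G$ provided $t$ commutes with $g$ at each pair $w=(\varphi,a)$ such that $E(a)$ and $gE(a)g^{-1}$ both lie in $P$. For such a pair $gw$ is a point of $\mcY_{G_{P_g}}$, and there the required identity is the definition of $c_g$. Hence $L(M')\cong\mcL$.
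\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
By Theorem~\ref{thm:main2} and Lemma~\ref{le:coarse} one has $T(G)\otimes\bbQ\cong\Pic(X)\otimes\bbQ$. A numerically trivial line bundle on $X$ has a power of the form $\tau(M)$. Then $\lambda(M)=0$, so $M$ has finite order by Theorem~\ref{thm:kernel}, and so does the bundle. This gives the assertion about the rank.

By \eqref{eq:balmer} and Theorem~\ref{thm:main1}, the $\bbZ[1/p]$-module $\Pic(X)\otimes\bbZ[1/p]$ is finitely generated. For a prime $\ell\ne p$, the group $\Pic^0(X)(k)$ thus has finite $\ell$-primary torsion. So $\Pic^0(X)_{\mathrm{red}}$ has neither a toric nor an abelian part.
\end{proof}

\section{Examples}
\label{sec:examples}
Let $\mathfrak g$ be a finite dimensional restricted Lie algebra, and let $G$ be the corresponding group scheme of height one. Then $\pi$ is trivial, and $Y$ is the projectivisation of the restricted nullcone
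\[
\mathcal N:=\{v\in\mathfrak g\mid v^{[p]}=0\}\,.
\]
Theorem~\ref{thm:main2} reads
\[
T^+(G)\otimes\bbZ[1/p]\cong\Pic(\mathbb P(\mathcal N))\otimes\bbZ[1/p]\,.
\]
For $\mathfrak{sl}_2$ and $p$ odd, $\mathbb P(\mathcal N)$ is a conic and the right hand side is $\bbZ[1/p]$.

The next result applies to every nonzero $p$-nilpotent $\mathfrak g$. It is the analogue of Alperin's rank formula for $p$-groups.

\begin{corollary}
Suppose $\mathfrak g$ has a central element $z\ne0$ with $z^{[p]}=0$. Let $n$ be the number of connected components of the projective variety $Z\subseteq\mathbb P(\mathfrak g/kz)$ defined by $\mathcal N/kz$. Then $T(G)$ has rank $n$, and $T^+(G)$ is the direct sum of $\bbZ^n$ and a finite $p$-group.
\end{corollary}

\begin{proof}
The cone $\mathcal N$ is stable under translation by $kz$, so $Y$ is the projective cone over $Z$ with vertex $[z]$. If $Z$ is empty then $Y$ is a point, and the result is clear.

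Otherwise, $Y$ is obtained from a $\mathbb P^1$-bundle $\widetilde Y$ over $Z$ by contracting a section. By \cite[Lemma~4.6]{BS}, a line bundle on $Y^\pf$ amounts to a line bundle on $\widetilde Y^\pf$ together with a trivialisation along the section. Any two trivialisations differ by a unit on $\widetilde Y^\pf$. Since $\Pic(\widetilde Y)=\Pic(Z)\oplus\bbZ^n$, we get $\Pic(Y^\pf)\cong\bbZ[1/p]^n$. Now apply Theorems~\ref{thm:main1} and~\ref{thm:main2}.
\end{proof}

\begin{example}
Let $\mathfrak g$ be the Heisenberg algebra, with basis $v_1,v_2,z$, bracket $[v_1,v_2]=z$, and $p$-map vanishing on the basis. If $p$ is odd then $\mathcal N=\mathfrak g$, so $Z=\mathbb P^1$ and the rank is one. If $p=2$ then $\mathcal N$ is the union of two planes, so $Z$ consists of two points and the rank is two.
\end{example}

\begin{example}
When $G$ is a finite group, $\mcY_G$ is the quotient by $G$ of the union of the projective spaces $\mathbb P(E\otimes k)$, glued along inclusions. Here Corollary~\ref{cor:rank} recovers Balmer's rational isomorphism \cite{Ba10}, and Theorem~\ref{thm:main2} may be compared with Grodal's description \cite{Grodal} of the modules that are trivial on a Sylow subgroup.

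Inverting $p$ is unavoidable in Theorem~\ref{thm:main2}. For the quaternion group of order eight, with $p=2$, the stack has no nontrivial line bundles, whereas $\Omega k$ has order four in $T(G)$.
\end{example}

\end{document}
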